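# Classification of semisimple Frobenius manifolds and cohomological field theories of charge one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hertling proved that semisimple polynomial Frobenius manifolds with positive degrees come from finite Coxeter groups. These have charge less than one. We settle the boundary case of charge one, where exactly one flat coordinate has degree zero.

If the Euler field is linear, the generically semisimple solutions of WDVV form exactly eleven classes under $\mathrm{SL}(2,\mathbb C)$, all attached to elliptic root systems. Trigonometric polynomial solutions all come from the extended affine Weyl groups of Dubrovin and Zhang. Exactly four of the eleven classes extend to all genera. Hence every generically semisimple conformal cohomological field theory with these degrees is an $\mathrm{SL}(2,\mathbb C)$-transform of the Gromov–Witten theory of an elliptic orbifold line.

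## 1. Introduction

### 1.1. Setting

Let $M=\mathbb C^{n-1}\times B$, where $n\ge2$ and $B\subset\mathbb C$ is a simply connected domain. Suppose $M$ is a Frobenius manifold with flat coordinates $t^1,\dots,t^{n-1},t^n=\tau$, metric $\eta_{ij}=\delta_{i+j,n+1}$, unit $e=\partial_1$, and Euler field
$$E=\sum_{i<n}d_it^i\partial_i+r\,\partial_\tau,\qquad 1=d_1>d_2\ge\dots\ge d_{n-1}>d_n=0,\qquad d_i+d_{n+1-i}=1.\tag{1}$$
We always assume that the product is **generically semisimple**. We consider two types.

* **Elliptic type:** $r=0$. The potential is then a polynomial in $t^1,\dots,t^{n-1}$ with coefficients holomorphic in $\tau$, and semisimplicity forces $n\ge3$. Since $B$ may be arbitrarily small, this covers all germs at $t=0$ with such an Euler field.
* **Trigonometric type:** $r>0$, $B=\mathbb C$, and the structure constants are polynomials in $t^1,\dots,t^{n-1}$ and $q=e^\tau$.

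The group $\mathrm{SL}(2,\mathbb C)$ acts on structures of elliptic type, wherever $c\tau+d\neq0$ ([D, Appendix B], [Ba]). This *Möbius transformation* keeps $\circ,e,E$ and replaces $\eta$ by $(c\tau+d)^{-2}\eta$. The new flat coordinates are
$$\hat\tau=\frac{a\tau+b}{c\tau+d},\qquad \hat t^i=\frac{t^i}{c\tau+d}\quad(1<i<n),\qquad \hat t^1=t^1+\frac{c\sum_{1<i<n}t^it^{n+1-i}}{2(c\tau+d)}.\tag{2}$$
Basalaev [Ba] lifted this action to cohomological field theories (CohFTs). He used the Givental element $R^\sigma(z)=1+\sigma z\,\eta(e,\cdot)\,e$, which acts in genus zero as the Möbius transformation with $(c,d)=(-\sigma,1)$.

### 1.2. Previous results

For charge less than one, the classification is Dubrovin's conjecture, proved by Hertling [H]. At charge one there are two known constructions. Dubrovin and Zhang [DZ1] obtained manifolds of trigonometric type from extended affine Weyl groups. Saito [S2] and Satake [Sat] attached a manifold $M_{\mathcal R}\cong\mathbb C^{n-1}\times\mathbb H$ of elliptic type to each elliptic root system $\mathcal R$ of codimension one.

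To my knowledge, the converse statements were known only in low dimension. Dubrovin [D] treated $n=3$. Morrison and Strachan [MS] classified the modular solutions of elliptic type for $n\le4$ and conjectured that there are finitely many in all. They also record the completeness of the trigonometric construction as an open conjecture.

In higher genus, quasi-modularity and the Landau–Ginzburg/Calabi–Yau correspondence were proved for particular theories, by mirror symmetry or by explicit computation [KS, MR, MRS, ST, SZ1, SZ2].

### 1.3. New results

**Theorem A.** *Every Frobenius manifold of elliptic type is, after a Möbius transformation, isomorphic to the part of $M_{\mathcal R}$ over an open subset of $\mathbb H$, for exactly one $\mathcal R$ in the following table. All eleven occur.*

| $\mathcal R$ | $n$ | $(d_1:\dots:d_{n-1})$ | $\gamma$ |
|---|---|---|---|
| $A_1^{(1,1)*}$ | 3 | 2, 1 | $-1/16$ |
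| $B_2^{(2,1)}$ | 4 | 2, 1, 1 | $-1/24$ |
| $G_2^{(1,1)}$ | 4 | 2, 1, 1 | $-1/24$ |
| $G_2^{(3,1)}$ | 4 | 3, 2, 1 | $-1/18$ |
| $B_3^{(1,1)}$ | 5 | 2, 1, 1, 1 | $-1/48$ |
| $F_4^{(1,1)}$ | 6 | 3, 2, 2, 1, 1 | $-1/36$ |
| $F_4^{(2,1)}$ | 6 | 4, 3, 2, 2, 1 | $-1/32$ |
| $D_4^{(1,1)}$ | 6 | 2, 1, 1, 1, 1 | 0 |
| $E_6^{(1,1)}$ | 8 | 3, 2, 2, 2, 1, 1, 1 | 0 |
| $E_7^{(1,1)}$ | 9 | 4, 3, 3, 2, 2, 2, 1, 1 | 0 |
| $E_8^{(1,1)}$ | 10 | 6, 5, 4, 4, 3, 3, 2, 2, 1 | 0 |

The number $\gamma=\frac n{48}-\frac14\sum_{i=1}^n(d_i-\frac12)^2$ is used in §7. Theorem A proves the finiteness conjecture of [MS] up to $\mathrm{SL}(2,\mathbb C)$, without assuming modularity.

**Theorem B.** *Every Frobenius manifold of trigonometric type is, up to a constant rescaling of $\eta$, isomorphic to one of the Dubrovin–Zhang manifolds.*

These are indexed by a root system and a node $k$. In Bourbaki's numbering the pairs are
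$$(A_l,\text{ any }k),\quad (B_l,l-1),\quad (C_l,l),\quad (D_l,l-2),\quad (E_{6,7,8},4),\quad (F_4,2),\quad (G_2,2).\tag{3}$$

Let $V=\langle e_1,\dots,e_n\rangle$ be a purely even space, with $\eta$ and $d_i$ as in §1.1, and put $\nu_i=1-d_i$. Call a CohFT $\Omega$ on $V$ with unit $e_1$ *conformal of charge one* if $\Omega_{g,k}(e_{i_1},\dots,e_{i_k})$ has complex cohomological degree $g-1+\sum_j\nu_{i_j}$. A *rescaling* replaces $\eta$ by $\kappa\eta$ and $\Omega_{g,k}$ by $\kappa^{1-g}\Omega_{g,k}$.

**Theorem C.** *Let $\Omega$ be a conformal CohFT of charge one whose formal genus-zero product is generically semisimple. Then $n\in\{6,8,9,10\}$. Let $\mathcal X$ be $\mathbb P^1_{2,2,2,2}$, $\mathbb P^1_{3,3,3}$, $\mathbb P^1_{4,4,2}$ or $\mathbb P^1_{6,3,2}$, respectively. Up to isomorphism and rescaling,*
$$\Omega=R^\sigma\cdot\Omega^{\mathcal X,q}\qquad\text{for some }\sigma\in\mathbb C\text{ and }0<|q|<1,$$
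*where $\Omega^{\mathcal X,q}$ is the Gromov–Witten CohFT of $\mathcal X$ evaluated at the Novikov parameter $q$.*

No convergence, geometric origin or initial correlators are assumed. In particular, every Landau–Ginzburg theory satisfying these hypotheses obeys the Landau–Ginzburg/Calabi–Yau correspondence in all genera, at the level of cohomology classes, through the action of [Ba].

The main difficulty is that the dependence on $\tau$ is transcendental. In §3 we show that it is induced by a finite-dimensional algebraic group of automorphisms of a Weyl algebra. This forces the monodromy to have a finite braid orbit, and hence a finite linear part (§4). A finite cover of each slice is then a cone over an abelian variety (§5) or an algebraic torus (§6).

## 2. Periods

We use the standard facts on Frobenius manifolds from [D, Lecture 3 and Appendix G]. Put $e_i=\partial_i$, $C_i=e_i\circ$, $U=E\circ$ and $Q=\operatorname{diag}(\nu_i)$. The entry $(C_i)^a_b$ is homogeneous of degree $\nu_i+\nu_b-\nu_a$, where $\deg q=r$. The $\eta$-adjoint of $Q$ is $1-Q$, and $U(t+\lambda e)=U(t)+\lambda$. The operators
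$$\partial_i+C_i/z,\qquad z\partial_z+Q-U/z\tag{4}$$
commute.

Near a semisimple point the eigenvalues $u_1,\dots,u_n$ of $U$ are coordinates, and the $du_j$ are the characters of the tangent algebra. Call a point *tame* if the $u_j$ are distinct. Write $M_\tau=\mathbb C^{n-1}\times\{\tau\}$ for a slice.

**Lemma 1.** *The numbers $d_i$ and $r$ are rational.*

*Proof.* Homogeneity of the monomials in the $C_i$ is a system of rational linear equations for $d_2,\dots,d_{n-1}$, and for $r$ in the trigonometric case. It suffices to show that its solution is unique.

Another solution gives a field $E'$ with $\mathcal L_{E-E'}(\circ)=0$. So $E-E'$ has constant coefficients in canonical coordinates, and $(E-E')\circ$ has constant characteristic polynomial. By degree, this operator is nilpotent at $t^1=\dots=t^{n-1}=0$ (with $q=0$ in the trigonometric case). Generic semisimplicity gives $E=E'$. ∎

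Identify vectors and covectors by $\eta$. The intersection form $I(\xi,\xi')=\eta(U\xi,\xi')$ is a flat metric on the cotangent bundle outside $\Delta=\{\det U=0\}$. It satisfies
$$\mathcal L_eI=\eta^{-1},\qquad\mathcal L_e\eta^{-1}=0,\qquad\mathcal L_EI=0,\qquad I(d\tau)=E.\tag{5}$$
The pair $(I,e)$ determines the Frobenius structure. Indeed, it determines $\eta$ and $U$, and at a tame point the idempotents are the components of $e$ in the eigenspaces of $U$.

A *period* is a local function whose differential is parallel for $I$. The gradients of periods are the solutions of
$$U\partial_i\xi+C_iQ\xi=0\qquad(1\le i\le n).\tag{6}$$
On the line $t-\lambda e$ this becomes the Fuchsian system
$$(U-\lambda)\,\partial_\lambda\xi=Q\xi.\tag{7}$$

Let $\mathcal P$ be the $(n+1)$-dimensional space of periods at a base point, with the form $(x,y)=I(dx,dy)$. Put $\mathcal V=\mathcal P/\mathbb C$. The function $\tau$ is a period, with $(\tau,x)=Ex$ and $(\tau,\tau)=r$. Evaluation of periods gives a multivalued developing map from $M\setminus\Delta$ to the affine space
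$$\mathbb A=\{\varphi\in\mathcal P^*:\varphi(1)=1\}.$$
Let $\Gamma$ be its monodromy group. In $\mathbb A$, the field $E$ is constant.

Let $Z\subset\Delta$ be the locus where $0$ is a multiple eigenvalue of $U$. Near a point of $\Delta\setminus Z$, the small eigenvalue $u$ is a coordinate. If $\pi$ is its spectral projector, then
$$U^{-1}\textstyle\sum_i C_i\,dt^i=\pi\,du/u+\text{holomorphic}.$$
So (6) is logarithmic, with residue $\pi Q$ of rank one and trace $\frac12$. It therefore has $n-1$ holomorphic solutions and one solution $u^{-1/2}\xi_0$, where $\xi_0$ is holomorphic and equals $du$ along $\Delta$. On the double cover with coordinate $\sqrt u$, these solutions form a holomorphic coframe. This gives the following local description.

> **(P)** On this double cover the developing map is a local biholomorphism, and the deck transformation is an orthogonal reflection.

Choose a line $t-\lambda e$ through a tame point. Its standard loops around $u_1,\dots,u_n$ generate $\pi_1(M\setminus\Delta)$. This is the Zariski–van Kampen argument, which applies because $\det U$ is monic in $t^1$ and the other coordinates range over a simply connected base. The same holds in any slice containing a tame point. So $\Gamma$ is generated by reflections
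$$s_i(x)=x-(x,\alpha_i)\alpha_i,\qquad\alpha_i\in\mathcal P,\quad(\alpha_i,\alpha_i)=2,\quad1\le i\le n.$$

**Lemma 2.** *The $\alpha_i$ span $\tau^\perp\subset\mathcal V$. The eigenvalues of $s_1\cdots s_n$ are roots of unity.*

*Proof.* A vector orthogonal to all $\alpha_i$ gives a single-valued solution of (7). By the local description it is entire. Since $\infty$ is a regular singularity, it is a polynomial. Its leading term $v\lambda^k$ satisfies $Qv=-kv$, so $k=0$ and $v\in\mathbb Ce$. As $e$ is the gradient of $\tau$, this proves the first claim. The second follows from Lemma 1, because the exponents of (7) at infinity are the $\nu_i$ up to sign. ∎

Put $\mathfrak h=\tau^\perp/(\tau^\perp\cap\mathbb C\tau)$. This is a nondegenerate quadratic space. Its dimension $l$ is $n-2$ in the elliptic case and $n-1$ in the trigonometric case. Let $W\subset O(\mathfrak h)$ be the image of $\Gamma$.

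## 3. The braid orbit is finite

The next lemma is a form of the usual Laplace correspondence between (4) and (7).

**Lemma 3.** *Let $U,Q$ be holomorphic matrix functions on a manifold $X$, with $U$ of simple spectrum. Suppose $TX$ is spanned by vector fields $v$ for which some operator $v+A_v$ commutes with $z\partial_z+Q-U/z$. Here $A_v$ is a matrix Laurent polynomial in $z$ with holomorphic coefficients. Then the character of the monodromy representation of (7) is locally constant on $X$.*

*Proof.* Consider sequences $(\xi_k)_{k\in\mathbb Z}$ of local holomorphic vector functions of $(x,\lambda)\in X\times\mathbb C$ with $\partial_\lambda\xi_k=\xi_{k+1}$. Let $z$ and $\theta=z\partial_z$ act by
$$(z\xi)_k=\xi_{k-1},\qquad(\theta\xi)_k=\lambda\xi_{k+1}+k\xi_k.$$
Then $[\theta,z]=z$, as required. The kernel of $\theta+Q+s-U/z$ is given by the equations
$$(U-\lambda)\partial_\lambda\xi_k=(Q+s+k)\xi_k.$$
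Locally on $X$, for $s$ in an open set, all matrices $Q+s+k$ are invertible. Then $\xi\mapsto\xi_0$ identifies this kernel with the solutions of the equation for $k=0$. The inverse uses differentiation and the recursion $\xi_k=(Q+s+k)^{-1}(U-\lambda)\xi_{k+1}$.

Thus $v+A_v$ acts on these solutions. It satisfies the Leibniz rule and commutes with analytic continuation. If $\Xi$ is a fundamental matrix, then $(v+A_v)\Xi=\Xi K(x)$ for some matrix $K$. Every monodromy matrix $T$ therefore satisfies $v(T)=[T,K]$, so $v(\operatorname{tr}T)=0$. The traces are entire in $s$, so this also holds at $s=0$. ∎

**Proposition 4.** *Every slice $M_\tau$ contains tame points. For each tame $t\in M$ there are a smooth irreducible algebraic variety $X$ and regular matrix functions $\tilde U,\tilde Q$ on $X$ such that:*

1. *the hypotheses of Lemma 3 hold;*
2. *$(\tilde U,\tilde Q)=(U(t),Q)$ at some point of $X$;*
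3. *the map from $X$ to the configuration space of $n$ points, given by the spectrum of $\tilde U$, is dominant.*

*Proof.* In the trigonometric case the flow of $E$ permutes the slices transitively. By (4), we may take for $X$ the tame locus in $\mathbb C^{n-1}\times\mathbb C^*_q$.

Now assume elliptic type, and fix $\tau_0\in B$. In this proof, $i$ and $j$ range over $2,\dots,n-1$, and $t'=(t^i)$. Let $\mathcal D$ be the Weyl algebra over $\mathbb C[z]$ with generators $t^i,p_i$ and $[p_i,t^j]=z\delta_i^j$. Grade it by
$$\deg t^i=d_i,\qquad\deg p_i=\nu_i,\qquad\deg z=1.$$
These degrees are positive, so the graded pieces are finite-dimensional. Hence the graded $\mathbb C[z]$-automorphisms of $\mathcal D$ form a linear algebraic group. Let $G$ be its identity component.

The Lie algebra of $G$ consists of the derivations $\delta_H=z^{-1}[H,\cdot]$ with $H\in\mathcal D_1$. Indeed, given a derivation $\delta$ of degree zero, we must solve $\partial H/\partial p_i=\delta t^i$ and $\partial H/\partial t^i=-\delta p_i$ in normally ordered symbols. Applying $\delta$ to the commutation relations gives exactly the integrability conditions.

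*Step 1: all slices lie in one $G$-orbit.* Let $N_\tau=\mathbb C[t',z]\otimes V$, with $\deg e_a=\nu_a$. It is a graded $\mathcal D$-module, with $p_i$ acting as $z\partial_i+C_i(t',\tau)$.

We have $p_ie=e_i$ and $p_ip_je=e_i\circ e_j$. The coefficient of $e_n$ in $e_i\circ e_j$ is $\eta_{ij}$. Hence $e_n=H_\tau e$ for some $H_\tau\in\mathcal D_1$ holomorphic in $\tau$, and $e$ generates $N_\tau$. Write $N_\tau=\mathcal D/J_\tau$. In each degree the $J_\tau$ form a holomorphic vector bundle over $B$.

The operator $z\partial_\tau+C_n$ commutes with $\mathcal D$ and sends $e$ to $H_\tau e$. Apply it to $a_\tau e=0$, where $a_\tau$ is a holomorphic section of $J_\tau$. This gives $z\dot a_\tau+a_\tau H_\tau\in J_\tau$. Since $H_\tau a_\tau\in J_\tau$ and $N_\tau$ has no $z$-torsion,
$$\dot a_\tau-\delta_{H_\tau}a_\tau\in J_\tau.$$
Therefore $J_\tau=h(\tau)J_{\tau_0}$, where $h:B\to G$ solves $\dot h=\delta_{H_\tau}h$ with $h(\tau_0)=1$.

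Put $N=N_{\tau_0}$. For $\varphi\in G$, let $N^\varphi$ denote $N$ with $a\in\mathcal D$ acting as $\varphi(a)$. We have shown that
$$N_\tau\cong N^{h(\tau)^{-1}}.\tag{8}$$

*Step 2: tame points.* The ring $\mathcal D/(J_\tau+z\mathcal D)$ is $(\mathbb C[t']\otimes V,\circ)$. It is reduced exactly when $M_\tau$ contains a semisimple point. By Step 1 these rings are all isomorphic, so every slice contains a semisimple point.

Suppose $u_a=u_b$ identically on the slice near such a point. Then the characters $du_a$ and $du_b$ agree on $e_1,\dots,e_{n-1}$. These vectors generate the algebra, so $a=b$. Hence every slice contains tame points.

*Step 3: an algebraic family.* Take $\tau_0=\tau(t)$. Let $G^\circ$ be the set of $\varphi$ for which the graded map
$$\mathbb C[t',z]\otimes V\longrightarrow N,\qquad f\otimes v\mapsto\varphi(f)v\tag{9}$$
is bijective. It contains the identity.

We claim that bijectivity in degrees $\le2$ suffices, so that $G^\circ$ is Zariski open. In that case $N/(z,\varphi(t'))N$ is spanned by $V$ in degrees $\le2$, and vanishes in degrees in $(1,2]$. It is a cyclic module over the commutative ring $\mathcal D/z$, whose generators have degree less than $1$. So it vanishes in all degrees greater than $1$. By graded Nakayama, (9) is surjective, and by dimension it is bijective.

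Let $\mathcal D$ act on $\mathcal O(G^\circ)\otimes N$ by $(af)(\varphi)=\varphi(a)f(\varphi)$, and trivialize this module by (9). Then $p_i=z\partial_i+K_i+zK_i'$, with matrices $K_i,K'_i$ regular in $(\varphi,t')$. Higher powers of $z$ do not occur, because $\nu_i+\nu_b-\nu_a<2$.

Let $\mathrm{Gr}=z\partial_z+\sum d_it^i\partial_i+Q$ be the grading operator. Adjoin $t^1$ as a parameter and put
$$\Theta=\mathrm{Gr}-z^{-1}\Big(t^1+\sum d_it^ip_i\Big)=z\partial_z+\tilde Q-\tilde U/z,$$
where $\tilde U=t^1+\sum d_it^iK_i$ and $\tilde Q=Q-\sum d_it^iK'_i$. The commutation relations show that $\Theta$ commutes with $p_i/z$ and with $\partial_1+1/z$.

Let $v_H$ be the vector field on $G$ tangent to the curves $\exp(\epsilon\delta_H)\varphi$. Then $v_H(\varphi(a))=z^{-1}[H,\varphi(a)]$. So the operator $v_H-H/z$, with $H$ acting on $N$ without twist, commutes with the twisted action of $\mathcal D$. It has degree zero, so it commutes with $\Theta$. In the trivialization (9) it has the form required by Lemma 3.

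Take for $X$ the locus in $G^\circ\times\mathbb C^{n-1}$ where $\tilde U$ has simple spectrum. We have proved (1), and (2) holds at $\varphi=1$. Finally, $\tilde U$ is the action of $t^1+\sum d_it^ip_i$ on $N^\varphi/zN^\varphi$. By (8), its spectra include all spectra of $U$ on slices near $\tau_0$. These contain an open set, which proves (3). ∎

The braid group acts on tuples of vectors of norm $2$ by the Hurwitz moves
$$(\dots,b_i,b_{i+1},\dots)\mapsto(\dots,s_{b_i}b_{i+1},b_i,\dots).$$

**Corollary 5.** *As $(b_1,\dots,b_n)$ ranges over the Hurwitz orbit of $(\alpha_1,\dots,\alpha_n)$, the numbers $(b_i,b_j)$ form a finite set.*

*Proof.* A dominant morphism of smooth irreducible varieties induces a map of fundamental groups whose image has finite index. By Lemma 3 and Proposition 4, a finite-index subgroup of the braid group therefore fixes the character of the monodromy of (7). Now use $\operatorname{tr}_{\mathcal V}(s_bs_{b'})=n-4+(b,b')^2$. ∎

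## 4. The linear monodromy is finite

Finite Hurwitz orbits of reflections were studied by Dubrovin and Mazzocco [DM] for triples, by Michel [Mi] for Euclidean reflections, and by Stefanov [St] in general. Lemma 2 allows a short direct proof of what we need.

**Proposition 6.** *The Gram matrix $((\alpha_i,\alpha_j))$ is real and positive semidefinite, and $W$ is a finite real reflection group.*

*Proof.* Equip $\mathbb C^n$ with this Gram matrix and with the reflections in its basis vectors. By Lemma 2, its quotient by the radical is $\mathfrak h$. The reflections act trivially on the radical. So their product $c$ has only roots of unity as eigenvalues.

Hurwitz moves take bases to bases and preserve $c$. They can move any subset of a basis to the front without changing its members.

Let $(b_1,\dots,b_n)$ be a basis in the orbit, and put $c_m=s_{b_1}\cdots s_{b_m}$.

*Claim: every eigenvalue $\kappa$ of $c_m$ on $\langle b_1,\dots,b_m\rangle$ is a root of unity.*

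Powers of the full twist on the first $m$ strands produce the tuples $(\pm c_m^kb_1,\dots,\pm c_m^kb_m,b_{m+1},\dots,b_n)$. Let $v$ be an eigenvector for $\kappa$ and let $j>m$. By Corollary 5, the numbers $(c_m^kv,b_j)=\kappa^k(v,b_j)$ form a finite set. If $\kappa$ is not a root of unity, then $(v,b_j)=0$ for all $j>m$. This gives $cv=\kappa v$, a contradiction. The claim follows.

For $m=2$ we have $(b_1,b_2)^2=2+\kappa+\kappa^{-1}$. So all Gram entries are algebraic integers in a totally real number field $\Bbbk$.

Suppose the Gram matrix is not semidefinite. Move a minimal subset that is not semidefinite to the front. By minimality, its real span is nondegenerate of signature $(m-1,1)$. Each $s_{b_i}$ with $i\le m$ preserves each half of the light cone. By Brouwer's theorem, $c_m$ has an eigenvector $v$ in the closed cone with positive eigenvalue. By the claim, $c_mv=v$.

The equation $s_{b_1}v=s_{b_2}\cdots s_{b_m}v$ and linear independence give $(v,b_1)=0$. Inductively, $(v,b_i)=0$ for all $i\le m$. This contradicts nondegeneracy.

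The properties we used are preserved by Galois conjugation, so all conjugates of the Gram matrix are semidefinite. Hence $\operatorname{Tr}_{\Bbbk/\mathbb Q}(\cdot,\cdot)$ is positive definite on $\Bbbk^n/\mathrm{rad}$. The group $W$ preserves this form and the lattice given by the image of $\mathcal O_\Bbbk^n$. So $W$ is finite. ∎

## 5. Proof of Theorem A

### 5.1. Each slice gives an abelian variety

Fix $\tau$. By Proposition 4, $Z\cap M_\tau$ has codimension at least two in $M_\tau\cong\mathbb C^{l+1}$, and the monodromy group of $M_\tau\setminus\Delta$ is $\Gamma$. Let $Y\to M_\tau$ be the normal finite cover with group $W$, branched along $\Delta$. Let $Y^\circ$ be the preimage of $M_\tau\setminus Z$.

By Lemma 1, a multiple of $E$ generates an effective $\mathbb C^*$-action with positive weights. The monodromy along its orbits is a nonzero translation in the direction of $E$, which is trivial in $W$. So the action lifts to $Y$, and $P=\operatorname{Proj}\mathbb C[Y]$ is a normal projective variety of dimension $l$.

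By (P), $Y^\circ$ is smooth. The space $\mathfrak h$ gives $l$ closed, $\mathbb C^*$-invariant holomorphic $1$-forms on it. They are pointwise independent, with common kernel spanned by $E\ne0$. The stabilizer in $\mathbb C^*$ of a point of $Y^\circ$ is therefore finite and acts unipotently on the tangent space, so it is trivial.

Thus $P^\circ=Y^\circ/\mathbb C^*$ is smooth and has a coframe of closed forms. Its complement in $P$ has codimension at least two. The dual vector fields commute. They extend to $P$ by normality and are complete by compactness. So the additive group $\mathfrak h$ acts on $P$ with an open orbit $\mathfrak h/\Lambda_\tau\supset P^\circ$, where $\Lambda_\tau$ is discrete.

Any real linear function on $\mathfrak h$ vanishing on $\Lambda_\tau$ defines a pluriharmonic function on $P^\circ$. On a normal space, plurisubharmonic functions extend across analytic sets of codimension at least two [GR]. By the maximum principle on $P$, the function is constant.

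Hence $\Lambda_\tau$ spans $\mathfrak h$ over $\mathbb R$. The open orbit is then compact, so **$P=\mathfrak h/\Lambda_\tau$ is an abelian variety.**

### 5.2. Uniformization

The line bundle associated with $Y^\circ\to P^\circ$ extends to the smooth variety $P$. By normality, $\mathbb C[Y]=\bigoplus_{k\ge0}H^0(P,\mathscr L^k)$ for an ample line bundle $\mathscr L$. So $Y$ minus its vertex is a principal $\mathbb C^*$-bundle over $P$. Its universal cover $\tilde Y$ is a principal $\mathbb C$-bundle over $\mathfrak h$.

Let $\mathbb A_\tau\subset\mathbb A$ be the level set of $\tau$. The developing map is single-valued on the preimage of $Y^\circ$ in $\tilde Y$, since that set is simply connected. It extends to $\tilde Y\to\mathbb A_\tau$ by Hartogs' theorem. It commutes with the flow of $E$ and induces an affine isomorphism on the quotients by this flow. So it is biholomorphic.

Its inverse gives a surjection
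$$\Psi_\tau:\mathbb A_\tau\to M_\tau\setminus\{0\}$$
whose fibres are the $\Gamma$-orbits. Moreover, $\Gamma$ acts on $\mathbb A_\tau/\mathbb CE$ with linear part $W$ and translation lattice $\Lambda_\tau$.

The section $\tau\mapsto(1,0,\dots,0,\tau)$ avoids $\Delta$. Normalize all $\Psi_\tau$ by one branch of the developing map near this section. The resulting map $\Psi$ on $\mathbb A_B=\bigcup_{\tau\in B}\mathbb A_\tau$ is entire on each fibre and jointly holomorphic near a section. By Hartogs' lemma it is holomorphic.

Invariant holomorphic functions on $\mathbb A_B$ therefore descend to $M\setminus(\{0\}\times B)$, and they extend to $M$ because $l+1\ge2$. The homogeneous ones are polynomial in $t^1,\dots,t^{n-1}$. Hence
$$\text{the sheaf of rings generated by the $E$-homogeneous $\Gamma$-invariants is }\ \mathcal O_B[t^1,\dots,t^{n-1}].\tag{10}$$

### 5.3. The elliptic root system

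The group $W$ is irreducible. Otherwise the reflection group acting on $\mathbb A_\tau/\mathbb CE$ would split as a product, and so would its quotient $P/W$. But $P/W$ is a weighted projective space, which has second Betti number one.

Since $W$ preserves $\Lambda_\tau$, its traces on $\mathfrak h$ are rational. So $W$ is the Weyl group of a reduced irreducible root system $\Phi$. Rescale the $\alpha_i$ by positive numbers so that their images in $\mathfrak h$ lie in $\Phi$.

The $\alpha_i$ lie in the $n$-dimensional space $\mathcal P_0=\{x\in\mathcal P:Ex=0\}$, and they span it modulo constants. If they were dependent, the constant $1$ would not be in their span. They would then have a common zero in $\mathbb A$, fixed by $\Gamma$. This is impossible, since $\Gamma$ contains a nonzero translation.

So $\mathfrak F=\bigoplus\mathbb R\alpha_i$ is a real form of $\mathcal P_0$. It is positive semidefinite, and its radical is a real form of $\langle1,\tau\rangle$. The set $\mathcal R=\Gamma\{\alpha_1,\dots,\alpha_n\}$ generates the lattice $\bigoplus\mathbb Z\alpha_i$. It has integral Cartan numbers, is stable under its reflections, and is irreducible. These are Saito's axioms for an **elliptic root system** [S1].

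Let $a,b$ be a basis of the radical of this lattice. They are affine functions of $\tau$. An element of $\Gamma$ that is trivial in $W$ changes each element of $\mathfrak F$ by an element of $\mathbb Ra+\mathbb Rb$. So
$$\Lambda_\tau\subset a(\tau)\,\mathbb R\Phi+b(\tau)\,\mathbb R\Phi.$$
It follows that $a(\tau)$ and $b(\tau)$ are independent over $\mathbb R$ for every $\tau\in B$.

Apply the Möbius transformation $\eta\mapsto a(\tau)^{-2}\eta$. In suitable periods the metric inverse to $I$ is $2\,dx_0\,d\tau+\sum dx_j^2$. Formula (2), applied to this metric, shows that each $x\in\mathcal P_0$ is replaced by $x/a(\tau)$. We may therefore assume that $a=1$ and $b(B)\subset\mathbb H$.

Choose an isotropic $x_0\in\mathcal P$ with $(x_0,\mathfrak F)\subset\mathbb R$ and $(x_0,b)=1$. Then $\mathfrak F\oplus\mathbb Rx_0$ is Saito's hyperbolic extension, $\Gamma$ is its Weyl group, and $\{\operatorname{Im}b>0\}\subset\mathbb A$ is his domain. The quotient $\mathcal R/\mathbb Ra$ is reduced because $\Phi$ is. We use the following result.

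> **Theorem** ([S2]; [Sat, §§2–3]). The homogeneous invariants on this domain generate a polynomial ring over $\mathcal O_{\mathbb H}$ with $l+1$ generators of positive degree. Suppose the largest degree occurs only once, which is the meaning of "codimension one". Then the relative spectrum $M_{\mathcal R}$ of this ring has a Frobenius structure. Its intersection form is induced by $(\cdot,\cdot)$, and its Euler field is the grading, normalized to have largest degree $1$.

By (10) and (1), $\mathcal R$ has codimension one, and $M$ is identified with the part of $M_{\mathcal R}$ over $b(B)$. This identification preserves $I$ and $E$.

### 5.4. The Frobenius structures agree

The unit $e'$ of $M_{\mathcal R}$ has degree $-1$, so $e'=f(\tau)e$ with $f$ nowhere zero. From (5),
$$\mathcal L_{e'}I=f\eta^{-1}-f'\,(e\otimes E+E\otimes e),\qquad\mathcal L_{e'}^2I=-4ff'\,e\otimes e.$$
The last expression must vanish, so $f$ is constant. The flow of $E$ preserves $I$ and rescales $e$, so we may assume $f=1$. Since $(I,e)$ determines the Frobenius structure, the two structures coincide.

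### 5.5. The list

The group $\Gamma$ depends only on the mirrors of $\mathcal R$, and in §5.3 any primitive $a$ could be used. Put $L=\mathbb Z+\tau\mathbb Z$. In Saito's classification [S1], the systems with reduced finite quotient $\Phi$ have the following mirror arrangements, up to changes of origin, scale and marking. The degrees of the basic invariants are known from [L, BS, KP, S2].

1. The mirrors are $\alpha(x)\in L$ for all $\alpha\in\Phi$. The degrees are $1$ and the coefficients of the coroot of the highest root. The maximum is unique exactly for $B_3,D_4,E_6,E_7,E_8,F_4,G_2$.
2. $\Phi$ is $F_4$ or $G_2$, with $p=2$ or $3$ respectively. The mirrors are $\alpha(x)\in L$ for short roots and $\alpha(x)\in\mathbb Z+p\tau\mathbb Z$ for long roots. The degrees are $(4,3,2,2,1)$ and $(3,2,1)$.
3. The mirrors are $x_i\pm x_j\in L$ for $i\ne j$, and $x_i\in\Sigma+L$, where $\Sigma=\{0,\frac12\}$ or $\{0,\frac12,\frac\tau2\}$. The degrees are $(2,\dots,2,1,1)$ and $(2,\dots,2,1)$. The maximum is unique exactly for $l=2$ and $l=1$, respectively.

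Each arrangement is preserved by $b\mapsto-b$, so the orientation of the radical gives no further cases. We obtain the eleven rows of the table. They are distinguished by $W$ and the degrees, both of which are Möbius invariants.

Finally, each $M_{\mathcal R}$ is generically semisimple. Up to a unit, $\det U$ is the square of the Jacobian of the quotient map, so it is a reduced equation of the branch divisor. Hence $\det(U(t)-\lambda)=\det U(t-\lambda e)$ generically has simple roots. This proves Theorem A. ∎

## 6. Proof of Theorem B

Here $n=l+1$ and $\mathcal V=\mathfrak h\oplus\mathbb C\tau$. Write $\mathbb A=\mathfrak h\times\mathbb C$ with coordinates $(x,\tau)$, in which $E=r\partial_\tau$. Put $\bar M=\operatorname{Spec}\mathbb C[t^1,\dots,t^l,q]$, a cone with positive weights.

### 6.1. A torus

Away from $\Delta$, the system (6) is logarithmic along $q=0$, with residue $U^{-1}C_nQ$. Consider the point $t^1=1$, $t^2=\dots=t^l=q=0$. There $C_n$ kills $e_2,\dots,e_n$ for degree reasons, so the residue vanishes. By flatness it vanishes along the whole connected set $\{q=0\}\setminus\Delta$.

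So (6) is regular on $\bar M\setminus\Delta$. In particular, at general points of $q=0$ the differentials of periods form a basis of the logarithmic $1$-forms.

Let $Y\to\bar M$ be the normal cover with group $W$, branched along $\Delta$, and let $Y^*=Y\cap\{q\ne0\}$. As in §5.1, $Y$ is a cone with positive weights. The constant vector fields on $\mathbb A$ have the form $U\xi$, with $\xi$ a solution of (6). By (P) and the preceding paragraph they are holomorphic on $Y$ in codimension one, hence everywhere. They commute with each other and with $E$, so they preserve the finite-dimensional graded pieces of $\mathbb C[Y]$.

Let $T$ be the Zariski closure of the group of graded automorphisms they generate. It is a connected commutative linear algebraic group. It preserves $Y^*$, since $q$ is an eigenfunction of each field. By (P), it has an orbit whose complement in $Y^*$ has codimension at least two.

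Since $T$ is commutative and acts faithfully, it acts freely on this dense orbit. So the orbit is affine. By normality it has the same regular functions as the affine variety $Y^*$, and therefore equals $Y^*$.

An additive character of $T$ now gives a regular function $f$ on $Y^*$ that is a period. Since $df$ is logarithmic, $f$ has no pole along $q=0$. The constant $Ef$ vanishes at the vertex, so $f$ has degree zero and is constant. Hence **$T$ is a torus.**

Thus $Y^*=\mathbb A/\Lambda$, where $\Lambda$ is generated by a complex basis. It follows that $M=\mathbb A/\Gamma$, and that the translation lattice $\Lambda\cap\mathfrak h$ of $\Gamma$ spans a real form $\mathfrak h_{\mathbb R}$ of $\mathfrak h$.

The group $\Gamma$ acts on the affine space $\mathfrak h/\mathfrak h_{\mathbb R}$ through a finite group, so it has a fixed point there. After a change of origin, $\Gamma$ is a discrete cocompact reflection group on $\mathfrak h_{\mathbb R}$. It is therefore the affine Weyl group of a reduced root system $\Phi$ [Bo, VI §2]. We do not yet know that $\Phi$ is irreducible.

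### 6.2. Coordinates

Near a general point of $q=0$ we have $x=x'-\omega\tau/2\pi i$, where $\omega$ is a constant vector and $(x',q)$ are local coordinates. Translation by $\omega$ comes from the monodromy around $q=0$, so it normalizes $\Gamma$. Hence $\omega$ is a coweight. By choosing the branch, we may take it dominant.

Let $\beta_j$ be the simple roots, $\omega_j$ the fundamental weights, and $\rho=\sum\omega_j$. For a dominant weight $\mu$ put
$$m_\mu=\sum_{\mu'\in W\mu}e^{2\pi i\langle\mu',x\rangle},\qquad y_j=e^{\langle\omega_j,\omega\rangle\tau}m_{\omega_j}.$$
The $m_{\omega_j}$ freely generate the ring of invariant Fourier polynomials. Each $m_\mu$ is the monomial of weight $\mu$ in these generators plus monomials of lower weight in the dominance order [Bo, VI §3].

Every regular function on $\bar M\cap\{q\ne0\}$ is a finite sum
$$\sum_{\mu,\,s\in\mathbb Z}c_{\mu,s}\,q^s\,e^{\langle\mu,\omega\rangle\tau}m_\mu.$$
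Its order along $q=0$ is the least $s$ that occurs, because distinct exponentials in $x'$ are linearly independent. Therefore
$$\mathbb C[\bar M]=\mathbb C[y_1,\dots,y_l,q],\qquad\deg y_j=r\langle\omega_j,\omega\rangle.$$
So the degrees of the $y_j$ are $d_1,\dots,d_l$ in some order. Exactly one of them, say $y_k$, has degree $1$, and $e$ is a constant multiple of $\partial/\partial y_k$.

### 6.3. The marked node

On $q=1$, both $\det U$ and the square of the Weyl denominator are reduced equations of the branch divisor. So they are proportional. As a polynomial in the $m_{\omega_j}$, this square contains the monomial of weight $2\rho$, and all its monomials have weight $\le2\rho$.

On the other hand, $\det U$ is homogeneous of degree $n$ and contains $y_k^n$. Put $\zeta=2\rho-n\omega_k=\sum b_j\beta_j$. Comparing weights and degrees gives
$$b_j\ge0\ \text{ for all }j,\qquad\langle\zeta,\omega\rangle\le0.$$
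For $j\ne k$ we have $2=\langle\zeta,\beta_j^\vee\rangle\le2b_j$, so $b_j>0$. Since $\omega$ is dominant, $\langle\beta_j,\omega\rangle=0$ for all $j\ne k$. All $y_j$ have positive degree. It follows that $\Phi$ is irreducible, that $\omega$ is a positive multiple of the $k$-th fundamental coweight, and that $b_k=0$.

Thus $\zeta$ is the sum of the positive roots of the subsystem obtained by deleting $k$, and
$$-\langle\zeta,\beta_k^\vee\rangle=n-2=l-1.\tag{11}$$
A component of this subsystem with $m$ nodes, attached to $k$ at the node $j$, contributes $b_j|\langle\beta_j,\beta_k^\vee\rangle|$ to the left side. Each connected subdiagram containing $j$ gives a positive root. So $b_j\ge m$, with equality only for a diagram of type $A_m$ with $j$ at an end.

The sizes $m$ add up to $l-1$. By (11), every component is therefore a chain of type $A$, attached by an end, with $\langle\beta_j,\beta_k^\vee\rangle=-1$. These are exactly the pairs (3).

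### 6.4. The metric

Identify weights and coweights by the standard invariant form $I_0=(\cdot,\cdot)_0$. For a suitable constant multiple $v$ of $\tau$ we have $y_j=e^{(\omega_j,\omega_k)_0v}m_{\omega_j}$. By irreducibility, $I=\kappa I_0+\kappa'\,\partial_v\otimes\partial_v$ for constants $\kappa,\kappa'$.

The coefficient of $y_k^2$ in $I(dy_k,dy_k)$ is
$$-4\pi^2\kappa\,(\omega_k,\omega_k)_0+\kappa'(\omega_k,\omega_k)_0^2.$$
It vanishes because $\mathcal L_e^2I=0$. This determines $\kappa'/\kappa$.

The Frobenius structure of [DZ1] for $(\Phi,k)$ lives on the same space with the same coordinates $y_j$. It has unit $\partial/\partial y_k$ and an intersection form of the same shape. So $I$ and $e$ agree with theirs up to constants. The flow of $E$ removes the constant in $e$, and the constant in $I$ rescales $\eta$. This proves Theorem B. ∎

## 7. Proof of Theorem C

We use two known results.

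* **Reconstruction** [T]. A semisimple CohFT with flat unit that is homogeneous for an Euler field is determined by its genus-zero part, through Givental's formula [G]. At tame points its classes are polynomials in the structure constants and coordinates, divided by powers of the discriminant of $\det(U-\lambda)$.
* **The genus-one identity** [DZ2, G]. For these classes in charge one, $\int_{\overline{\mathcal M}_{1,1}}\Omega_{1,1}(E)=\gamma$, with $\gamma$ as in §1.3.

*Convergence in genus zero.* As before, semisimplicity forces $n\ge3$. The coefficient of $e_n$ in $e_2\circ e_{n-1}$ is $1$. So the entries of $C_n$ are polynomials in the entries of $C_2,\dots,C_{n-1}$.

The equations $\partial_\tau C_i=\partial_iC_n$ are therefore a polynomial system of ordinary differential equations for the finitely many coefficients of the $C_i$ as polynomials in $t'$. A formal solution of such a system converges. So $\Omega$ defines a Frobenius manifold of elliptic type over a disc around $\tau=0$.

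*Genus zero determines $\Omega$.* For $t'\in\langle e_2,\dots,e_{n-1}\rangle$, define the shifted theory
$$\Omega^{t'}_{g,k}(\cdots)=\sum_{m\ge0}\frac1{m!}\,(\pi_m)_*\Omega_{g,k+m}(\cdots,t',\dots,t'),$$
where $\pi_m$ forgets the last $m$ points. Each extra insertion of $e_i$ lowers the cohomological degree by $d_i>0$, so the sum is finite. Thus $\Omega^{t'}$ is a homogeneous CohFT over $\mathbb C$, polynomial in $t'$.

By Proposition 4, a general $t'$ in the slice $\tau=0$ is tame. By reconstruction, the genus-zero part determines $\Omega^{t'}$ for general $t'$. By polynomiality it determines $\Omega=\Omega^0$.

*Only four classes survive.* The polynomial $\int\Omega_{1,1}^{t'}(E(t'))$ vanishes at $t'=0$ and equals $\gamma$ for general $t'$. Hence $\gamma=0$. By Theorem A and the table, $\mathcal R$ is $D_4^{(1,1)}$, $E_6^{(1,1)}$, $E_7^{(1,1)}$ or $E_8^{(1,1)}$, and $n=6,8,9,10$ respectively.

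*The Gromov–Witten theories.* The quantum cohomology of $\mathcal X$ is generically semisimple [Ke]. Its genus-zero coefficients are quasi-modular forms, not all constant [SZ1]. So it is of elliptic type over the half-plane $|e^\tau|<1$, whose boundary is a natural boundary for the potential.

Its degrees single out the same row of the table. By Theorem A, a Möbius transformation identifies it with a part of $M_{\mathcal R}$. This part is all of $M_{\mathcal R}$, since otherwise the potential would continue across the boundary.

The classes $\Omega^{\mathcal X,q}_{g,k}$ converge for $|q|<1$ (compare [CI, MRS]). To see this, apply reconstruction over the algebraic closure of $\mathbb C((q))$ to a general shift $t'$. Each shifted class is then a ratio of functions holomorphic on the unit disc, with poles only at non-tame points. The unshifted class is recovered by polynomial interpolation from finitely many shifts. By Proposition 4, these shifts can be chosen tame over any given $q\neq0$. So the class, a power series in $q$, is holomorphic on the whole disc.

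*Conclusion.* By Theorem A, the genus-zero germ of $\Omega$ is a Möbius transform of that of $\Omega^{\mathcal X,q}$ for some $0<|q|<1$. Centre $\tau$ at the corresponding point. The transformation then multiplies $\eta$ by $\kappa(1-\sigma\tau)^{-2}$ for some $\kappa\neq0$ and some $\sigma$.

The operator $z\,\eta(e,\cdot)\,e$ has degree zero, so $R^\sigma\cdot\Omega^{\mathcal X,q}$ is again conformal of charge one. By [Ba, §4], after rescaling by $\kappa$ it has the same genus-zero part as $\Omega$. Since the genus-zero part determines such a theory, the two CohFTs coincide. ∎
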